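# Noisy and robust matrix completion by convex programming at the optimal sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nuclear-norm penalized least squares estimates a $\mu$-incoherent $n\times n$ matrix of rank $r$ at the optimal noise-proportional rate from $O(\mu rn\log n)$ noisy entries, for $\mu r$ up to order $n^{0.99}$. This many entries are necessary even without noise. Nothing depends on the condition number, and the smallest nonzero singular value need only exceed the spectral norm of the noise by a constant factor. The best previous guarantee of this kind required order $\kappa^4\mu^2r^2n\log^3n$ entries, where $\kappa$ is the condition number. The result extends to robust losses, covering heavy tails and a constant fraction of outliers. The proof expands the estimator itself as a power series in the data and bounds all of its terms up to order $\log n$.

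## 1. Introduction and results

### 1.1 Setting

Let $M=U\Sigma V^\top\in\mathbb R^{n_1\times n_2}$ be a fixed matrix of rank $r\ge1$, with singular values $\sigma_1(M)\ge\dots\ge\sigma_r(M)>0$. Assume the standard incoherence condition
$$\max_i\|U^\top e_i\|^2\le \mu r/n_1,\qquad \max_j\|V^\top e_j\|^2\le\mu r/n_2 .$$
Put
$$n=n_1+n_2,\qquad L=\log n,\qquad \nu=\frac{\mu r}{\min(n_1,n_2)},\qquad 
\ell=\begin{cases}L&\text{if }\nu\le n^{-1/100},\\ L^3&\text{otherwise.}\end{cases}$$

We observe $Y_k=M_{x_k}+\varepsilon_k$. The errors are i.i.d. copies of a variable $\varepsilon$, independent of the positions $x_k$. All results hold in both usual sampling models:

* **Bernoulli sampling.** Each entry is observed independently with probability $p$. Put $m=pn_1n_2$.
* **Sampling with replacement.** There are $m\le n_1n_2$ independent uniform positions. Put $p=m/(n_1n_2)$.

For a convex loss $\rho$, the estimator $\widehat M$ minimizes, over all matrices $X$,
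$$F(X)=\mathcal L(X)+\lambda\|X\|_*,\qquad \mathcal L(X)=\frac1p\sum_k\rho(Y_k-X_{x_k}).\tag{1}$$
We write $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_\infty$ for the operator, Frobenius, nuclear and largest-entry norms, and $\circ$ for the entrywise product.

### 1.2 Previous results

In this discussion the matrices are square, $\sigma$ is the noise level, and $\kappa=\sigma_1(M)/\sigma_r(M)$. There are two benchmarks. The minimax Frobenius error is of order $\sigma\sqrt{rn/p}$ [9, 14]. Order $\mu rn\log n$ entries are necessary even when $\sigma=0$, provided $\mu r\log n=o(n)$ [4, 8].

**Robust convex estimators.** Elsener and van de Geer [7] analysed (1) for the Huber and absolute losses, under a known bound on the entries. Their error bounds depend on that bound and do not vanish with the noise. Such a term is typical of this literature; see [1, 9, 12, 13, 14] and the comparison in [15].

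**Noise-proportional error.** Candès and Plan [3] obtained an error of order $\sigma n^{3/2}$. Chen, Chi, Fan, Ma and Yan [5] reached the optimal rate for least squares, up to powers of $\kappa$. Wang and Fan [15] did so for noise with finite variance, using a nonconvex Huber algorithm, and posed the dependence on $r$ and $\kappa$ as an open problem.

| | Noise | Sample size | Required $\sigma_r(M)\big/(\sigma\sqrt{n/p})$ |
|---|---|---|---|
| [5] | sub-Gaussian | $\kappa^4\mu^2r^2n\log^3n$ | $\kappa^2\sqrt{\mu r\log n}$ |
| **Theorem 1** | sub-Gaussian | $\mu rn\log n$ | $1$ |
| [15] | finite variance | $\kappa^6\mu^2r^4n\log^2n$ | $\kappa^2\sqrt\mu\, r\log n$ |
| **Theorem 2(a)** | symmetric, finite variance | $\mu rn\log^{3/2}n$ | $1$ |
| **Theorem 2(b)** | finite variance | $\mu rn\log^{3/2}n$ | $\log^{1/4}n$ |

The table omits constants and takes $\ell=\log n$. With outliers, Chen, Fan, Ma and Yan [6] also need a sample size quadratic in $r$, and their admissible outlier fraction tends to zero.

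**No noise.** Exact recovery from $O(\mu rn\log n)$ entries was proved recently by Hariri [8] and by Yan et al. [16]. Both construct a dual certificate at $M$. Under noise, the standard certificate argument gives only the much weaker bound of [3].

### 1.3 New results

**Theorem 1 (least squares).** *Let $\rho(y)=y^2/2$. Suppose $\mathbb E\varepsilon=0$ and $(\mathbb E|\varepsilon|^k)^{1/k}\le\sigma\sqrt k$ for all $k\ge2$. There is an absolute constant $C$ with the following property. If $\lambda>0$ and*
$$p\ge C\nu\ell,\qquad C\sigma\sqrt{n/p}\le\lambda\le\sigma_r(M)/2,$$
*then with probability at least $1-n^{-10}$ the minimizer of (1) is unique, has rank exactly $r$, and satisfies*
$$\|\widehat M-M\|\le2\lambda,\qquad\|\widehat M-M\|_F\le2\lambda\sqrt r,\qquad\|\widehat M-M\|_\infty\le\lambda\nu\log n.\tag{2}$$

For square matrices with $\mu r\le n^{0.99}/2$, the choice $\lambda=C\sigma\sqrt{n/p}$ meets both benchmarks up to absolute constants.

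For robustness we use the pseudo-Huber loss $\rho_h(y)=h^2\sqrt{1+y^2/h^2}$.

**Theorem 2 (heavy tails and outliers).** *There are absolute constants $C_1,C_2,C$ with the following property. Let $\rho=\rho_h$, $\sigma>0$ and $\sigma_r(M)\ge C\lambda$. In each case below, the conclusions of Theorem 1 hold with the bounds in (2) multiplied by $C$.*

*(a) The law of $\varepsilon$ is symmetric and equals $(1-\gamma)Q_0+\gamma Q_1$, where $0\le\gamma\le0.99$, $\int y^2\,dQ_0\le\sigma^2$, and no moment condition is placed on $Q_1$. Moreover,*
$$p\ge C\big(\nu\ell\sqrt L+\gamma n\nu^2\ell^2\big),\qquad\lambda=C_1\sigma\sqrt{n/p},\qquad h=\sigma+C_2\lambda\nu\ell .$$

*(b) $\mathbb E\varepsilon=0$, $\mathbb E\varepsilon^2\le\sigma^2$, and*
$$p\ge C\nu\ell\sqrt L,\qquad\lambda=C_1\sigma L^{1/4}\sqrt{n/p},\qquad h=\sigma L^{-1/4}\sqrt{np}.$$

Both theorems follow from one general statement. Let $\rho$ be smooth and convex, put $\psi=\rho'$, and suppose $\psi(0)=0$. Normalize $\rho$ so that $\mathbb E\psi'(\varepsilon)=1$, which only rescales $\lambda$. Assume that for some $K\ge1$, $\tau>0$ and $v,B\ge0$,
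$$|\psi^{(j)}(y)|\le K\,j!\,\tau^{1-j}\quad(j\ge1),\qquad|\psi(y)|\ge\min(|y|,\tau)/K\qquad\text{for all }y\in\mathbb R,\tag{A1}$$
$$\mathbb E|\psi(\varepsilon)|^k\le k^{k/2}v^2B^{k-2}\quad(k\ge2).\tag{A2}$$
Put $b=\mathbb E\psi(\varepsilon)$.

**Theorem 3.** *There is $C_0=C_0(K)$ with the following property. Suppose that $\lambda>0$,*
$$p\ge C_0\nu\ell,\qquad C_0\Big(v\sqrt{\frac np}+\frac{B\sqrt L}p+n|b|\Big)\le\lambda\le\frac{\tau}{C_0\nu\ell},$$
*and $M$ has no singular value in $(\lambda/2,3\lambda/2)$. Then with probability at least $1-n^{-10}$ the minimizer of (1) is unique, has rank $r_\lambda=\#\{i:\sigma_i(M)>\lambda\}$, and satisfies (2).*

The last result covers the Huber and absolute losses of [7]. It needs no condition on the singular values and no bound on the entries. In exchange it assumes joint incoherence and measures the error in a weaker norm.

**Theorem 4.** *Let $\rho$ be convex and $1$-Lipschitz. Suppose that for some $\alpha\in(0,1]$ and $\sigma\ge0$,*
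$$R(y):=\mathbb E[\rho(\varepsilon-y)-\rho(\varepsilon)]\ge\alpha\min(y^2/\sigma,|y|)\qquad(y\in\mathbb R),$$
*where the minimum means $|y|$ if $\sigma=0$. Suppose also that $\|UV^\top\|_\infty^2\le\mu r/(n_1n_2)$. For suitable absolute constants, let $p\ge C\alpha^{-2}\nu\ell$ and $\lambda=C_1\sqrt{n/p}$. Then with probability at least $1-n^{-10}$ every minimizer satisfies*
$$\frac1{n_1n_2}\sum_{i,j}R(\widehat M_{ij}-M_{ij})\le\frac{C\sigma}{\alpha}\,\frac{rn}m,\qquad
\frac1{n_1n_2}\sum_{i,j}|\widehat M_{ij}-M_{ij}|\le\frac{C\sigma}\alpha\sqrt{\frac{rn}m}.$$

The condition on $R$ holds in each of these cases:

* the absolute loss, when $\varepsilon$ has median zero and density at least $\alpha/\sigma$ on $[-\sigma,\sigma]$;
* the $1$-Lipschitz Huber loss with threshold $2\sigma$, when $\varepsilon$ is symmetric and $\mathbb P(|\varepsilon|\le\sigma)\ge4\alpha$;
* the absolute loss with $\sigma=0$, when $\varepsilon$ is symmetric and $\mathbb P(\varepsilon=0)\ge\alpha$.

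When $\ell=L$, the last case gives exact recovery from $O(\mu rn\log n)$ entries with any fixed fraction below one corrupted. The corresponding bound in [11] is $O(\mu rn\log^2n)$.

**Limitations.** Theorems 1–3 exclude singular values comparable to $\lambda$. Our errors are identically distributed, whereas [15] allows unequal variances and avoids the factor $L^{1/4}$ in the error of Theorem 2(b). We do not claim that the sample sizes in Theorem 2, or in the case $\ell=L^3$, are optimal.

### 1.4 Method and credit

We write the optimality condition as a fixed-point equation, expand its solution to order $\log n$, and bound the terms by the moment method.

Choosing the moment order inversely proportional to the degree goes back to Candès and Tao [4]. Hariri [8] bounds the noiseless certificate using cumulants, a connectivity count, and a form of Lemma 7 below, whose construction he attributes to Albar, Junge and Zhao. We use the same three tools.

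The noisy problem requires three further steps. The expansion must include spectral thresholding and entrywise powers. The noise factors must cost no logarithm, which we achieve by a comparison in dimension $O(\log n)$ inspired by Bandeira and van Handel [2]. Finally, a perturbation argument identifies the series with the true minimizer without any restricted strong convexity.

## 2. The fixed-point equation

Sections 2–4 prove Theorem 3. Divide $M,X,\varepsilon$ by $\lambda$ and replace $\rho(y)$ by $\rho(\lambda y)/\lambda^2$. We may thus assume $\lambda=1$.

Below, $C$ denotes constants depending only on $K$. A small $\eta=\eta(K)\in(0,1)$ is fixed in Section 4, and the constants $C$ do not depend on it. If $C_0$ is large enough, the hypotheses give
$$\theta:=\frac{\nu\ell}{\eta^2}\le\min(p,\tau),\qquad v^2\le\frac{\eta^2p}n,\qquad B\le\frac{\eta p}{\sqrt L},\qquad|b|\le\frac\eta n.\tag{3}$$
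We have $n\nu\ge1$ and $\nu L\le1$. Since $C_0L/n\le p\le1$, we may assume that $n$ is large in terms of $K$ and $\eta$. Put $\Gamma=\sqrt{\ell/L}\in\{1,L\}$. If $\Gamma=1$, then $\theta\le n^{-1/200}$.

In matrix products we identify a real $n_1\times n_2$ matrix $X$ with its symmetric dilation $\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$. This preserves $\|\cdot\|$, $\|\cdot\|_\infty$ and entrywise products.

**Definition.** A complex $n\times n$ matrix is *$\delta$-thin* if it equals $A_1A_2^*$, where $\|A_1\|,\|A_2\|\le1$ and all rows of $A_1,A_2$ have Euclidean norm at most $\sqrt\delta$. *Thin* means deterministic and $\nu$-thin.

Adjoints of thin matrices are thin. Let $P$ be the orthogonal projection onto the range of the dilation of $M$. Then $P_{ii}\le\nu$, so every deterministic $A=PAP$ with $\|A\|\le1$ is thin. Let $\mathbf J$ be the $n_1\times n_2$ all-ones matrix and $E_x$ the matrix unit at position $x$. The dilations of $\mathbf J/n$ and $\nu E_x$ are also thin.

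Let $S$ be soft thresholding of singular values at level $1$. On dilations it is the spectral function $S(y)=\operatorname{sgn}(y)(|y|-1)_+$. Put
$$\Psi(\Delta)=\Delta-\nabla\mathcal L(M+\Delta).$$
Recall that $X=S(Z)$ if and only if $Z-X\in\partial\|X\|_*$. Hence
$$X=S(M+W)\ \Longrightarrow\ W-\Psi(X-M)\in\partial F(X),\tag{4}$$
and every minimizer satisfies $\widehat M=S\big(M+\Psi(\widehat M-M)\big)$. We expand both maps.

Put $\psi_j=(-1)^j\psi^{(j)}/j!$ and define random matrices
$$\xi^{(j)}=\frac1p\sum_k\psi_j(\varepsilon_k)E_{x_k}+\big(1_{j=1}-b\,1_{j=0}\big)\mathbf J\qquad(j\ge0).$$
Then $\mathbb E\xi^{(0)}=\mathbb E\xi^{(1)}=0$. By (A1) and Taylor's theorem,
$$\Psi(\Delta)=b\mathbf J+\xi^{(0)}+\sum_{j\ge1}\xi^{(j)}\circ\Delta^{\circ j}\qquad\text{if }\|\Delta\|_\infty<\tau.\tag{5}$$

A *mixture of mass $w$* means an integral against a deterministic complex measure of total variation at most $w$.

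**Lemma 5.** *There are an absolute constant $c\in(0,1/4]$ and a series*
$$\Phi(W)=\Phi_0+\sum_{k\ge1}\Phi_k(W,\dots,W),$$
*holomorphic and bounded by $C$ on a neighbourhood of $\{\|W\|\le c\}$, which equals $S(M+W)-M$ for real symmetric $W$ in this ball. The matrix $\Phi_0$ is thin. The multilinear map $\Phi_k(W_1,\dots,W_k)$ is a mixture of mass $C^k$ of products*
$$A_0W_1A_1\cdots W_kA_k,$$
*in which each $A_i$ is thin or the identity, and at least one $A_i$ is thin.*

*Proof.* The matrix $\Phi_0=S(M)-M$ equals $P\Phi_0P$ and has norm at most $1$. For real $y\ne\pm1$,
$$S(y)=y-\frac1{2\pi i}\oint_{|z|=1}\frac{z\,dz}{z-y}+\frac1{2\pi}\sum_{\pm}\ \mathrm{p.v.}\!\int_{\mathbb R}\frac{du}{\pm1+iu-y}.$$
On these three contours, the gap assumption shows that $G(z)=(z-M)^{-1}$ has norm at most $C/(1+|\operatorname{Im}z|)$. Substitute $y=M+W$ and expand
$$(z-M-W)^{-1}=\sum_{k\ge0}G(WG)^k.$$
The integrals with $k\ge1$ converge absolutely.

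Write $G=z^{-1}I+\widetilde G$. Then $\widetilde G=P\widetilde GP$, so $\widetilde G$ is $C/(1+|\operatorname{Im}z|)$ times a thin matrix. Multiplying out gives mixtures of mass $C^k$.

It remains to consider the products in which every $G$ is replaced by $z^{-1}I$. Their line integrals vanish for $k\ge1$. Their circle integrals vanish for $k\ge2$, and for $k=1$ the circle integral cancels the term $W$ coming from $y$. ∎

## 3. A moment bound for all terms of the expansion

In this section we use either Bernoulli sampling or *Poisson sampling*, in which each position is observed an independent Poisson$(p)$ number of times. In both, the data at different positions are independent and identically distributed.

Define two kinds of *terms* recursively.

* A *node of arity $j\ge0$* is $\xi^{(j)}\circ D_1\circ\dots\circ D_j$, where the arguments $D_i$ are chains. The node $\xi^{(0)}$ is called a *leaf*.
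* A *chain* is a matrix product whose factors are nodes or thin matrices, with at least one factor thin.

The *size* of a term $T$ is the total number of occurrences of thin matrices and of matrices $\xi^{(j)}$ in it. Let $a(T)$ be its number of leaves and $t(T)$ the sum of the arities of all its nodes. Taking adjoints preserves these notions.

**Proposition 6.** *Assume (A1), (A2) and (3). Let $T$ have size at most $s$, and let $q$ be a positive integer with $L\le qs\le200L$. Then*
$$\big(\mathbb E\|T\|^{2q}\big)^{1/2q}\le C^s\eta^{a(T)+t(T)}.$$
*If $T$ is a chain, then also*
$$\big(\mathbb E\|T\|_\infty^{2q}\big)^{1/2q}\le\nu L\,C^s\eta^{a(T)+t(T)}.$$

We first prove a deterministic estimate.

**Lemma 7.** *Let $A_k$ be $\delta_k$-thin for $k=1,\dots,d$. Fix a partition of $\{0,\dots,d\}$ and a set of allowed labels in $[n]$ for each class. Then, summing over allowed labelings $(i_0,\dots,i_d)$ that are constant on classes,*
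$$\Big|\sum\prod_{k=1}^dA_k(i_{k-1},i_k)\Big|\le n\prod_{k:\ k\text{ not first in its class}}\sqrt{\delta_k}\ \prod_{k:\ k-1\text{ not last in its class}}\sqrt{\delta_k}.$$
*Different classes may receive the same label.*

*Proof.* By thinness, $A_k(i,j)=w_k(i)^*u_k(j)$ for vectors of norm at most $\sqrt{\delta_k}$ with
$$\sum_iu_k(i)u_k(i)^*\preceq I,\qquad\sum_iw_k(i)w_k(i)^*\preceq I.$$
Define the scalars $u_0(i)=w_{d+1}(i)=n^{-1/2}$, which satisfy the same two inequalities.

Give each class an auxiliary space with orthonormal basis $e_0,e_1,\dots,e_n$. For $0\le k\le d$ put
$$O_k=\sum_{i\text{ allowed}}u_k(i)w_{k+1}(i)^*\otimes Q_k(i),$$
where $Q_k(i)$ acts on the tensor product of the auxiliary spaces, through the factor belonging to the class of $k$, as follows.

| Position of $k$ in its class | $Q_k(i)$ | Bound on the norm of $O_k$ |
|---|---|---|
| only element | $I$ | $1$ |
| first, not last | $e_0e_i^*$ | $\sqrt{\delta_{k+1}}$ |
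| last, not first | $e_ie_0^*$ | $\sqrt{\delta_k}$ |
| neither | $e_ie_i^*$ | $\sqrt{\delta_k\delta_{k+1}}$ |

The first bound is Cauchy–Schwarz. The next two follow by computing $O_kO_k^*$ and $O_k^*O_k$. In the last case $O_k$ is block diagonal.

Take the diagonal entry of $O_0\cdots O_d$ at the state in which every auxiliary vector is $e_0$. Exactly the labelings that are constant on classes survive, so this entry is $1/n$ times the required sum. Multiplying the norm bounds proves the lemma. ∎

### Proof of Proposition 6

Let $\mathcal E$ be one of
$$\operatorname{tr}(TT^*)^q\quad\text{(trace case)},\qquad\sum_{i,j}\big(T_{ij}(T^*)_{ji}\big)^q\quad\text{(entry case, $T$ a chain)}.$$
These dominate $\|T\|^{2q}$ and $\|T\|_\infty^{2q}$ respectively.

Expanding the matrix products writes $\mathcal E$ as a sum over labelings of index variables by $[n]$. Regard the variables as vertices of a graph. Each thin factor gives a *thin edge*, and each $\xi^{(j)}$ gives a *random edge* of arity $j$.

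Let $f$ be the number of thin edges, and put $a=2q\,a(T)$ and $t=2q\,t(T)$. There are at most $2qs$ edges and $2qs+1$ vertices. Also $t\le f$, since every chain has a thin factor of its own.

For a partition $\omega$ of the vertices, a *bundle* is a maximal set of random edges joining the same unordered pair of classes. A bundle $e$ has $a_e$ leaves and total arity $t_e$. Let $g_0$ be the number of bundles containing a leaf, and $g_1$ the number of other bundles.

**Step 1: cumulants.** Fix which vertices carry row labels and which carry column labels. There are at most $2^{2qs+1}$ choices. Every random edge must join a row vertex to a column vertex.

Apply the moment–cumulant formula to the random entries. A joint cumulant vanishes unless all its entries have the same position, and then it does not depend on that position. Thus a partition $\pi$ of the random edges contributes its product of cumulants times $Z(\omega)$, where:

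* $\omega$ is generated by identifying the row ends, and the column ends, within each block of $\pi$;
* $Z(\omega)$ is the sum of the product of the thin entries over labelings of the prescribed types that are constant on the classes of $\omega$.

Each $\pi$ refines the bundles of its $\omega$. For the fixed types, the contribution to $|\mathbb E\mathcal E|$ is therefore at most
$$\sum_\omega|Z(\omega)|\prod_e\mathcal W_e,\tag{6}$$
where $\mathcal W_e$ is the sum, over partitions of the bundle $e$, of the absolute products of cumulants.

Since $\xi^{(1)}$ is centred, $\mathcal W_e=0$ if $a_e=0$ and $t_e=1$. We may thus restrict (6) to partitions $\omega$ with
$$g_1\le t/2.\tag{7}$$

**Step 2: the weight of a bundle.** Define
$$w(0,t')=\theta^{1-t'},\qquad w(a',t')=\eta^{a'}(a')^{a'/2}\,n^{-1}L^{-(a'-2)_+/2}\,\theta^{-t'}\quad(a'\ge1).$$
We claim that
$$\mathcal W_e\le C^{a_e+t_e}\,\Gamma^{t_e}\,w(a_e,t_e).\tag{8}$$

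For a nonempty set $\beta$ of random edges with arities $j_1,\dots,j_{|\beta|}$, put
$$m(\beta)=p^{1-|\beta|}\,\mathbb E\prod_i\psi_{j_i}(\varepsilon).$$
Suppose $\beta$ has $a'$ leaves and $d$ other edges, of total arity $t'\ge d$. Then
$$|m(\beta)|\le C^{t'}w(a',t').\tag{9}$$
To see this, let $g$ be the product of the $d$ functions $\psi_{j_i}$ with $j_i\ge1$. By (A1), $|g|\le\bar g:=K^d\tau^{d-t'}$. We apply (3) in three cases.

* If $a'=0$, then $|m(\beta)|\le p^{1-d}\bar g\le K^d\theta^{1-t'}$.
* If $a'\ge2$, then (A2) gives $|m(\beta)|\le(a')^{a'/2}(v^2/p)(B/p)^{a'-2}p^{-d}\bar g$, which implies (9).
* Let $a'=1$. If $d=0$, then $m(\beta)=b$. Otherwise (A1) gives $|g'|\le2t'\bar g/\tau$, and so
$$|g(y)-g(0)|\le2t'\bar g\min(|y|,\tau)/\tau\le2t'K\bar g\,|\psi(y)|/\tau.$$
Hence $|m(\beta)|\le p^{-d}\bar g\,(|b|+4t'Kv^2/\tau)\le C^{t'}\eta\, n^{-1}\theta^{-t'}$.

The cumulant of a single edge is $0$ or $m(\beta)$. For $|\beta|\ge2$, the cumulant is $m(\beta)$ under Poisson sampling. Under Bernoulli sampling it is
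$$\sum(-1)^{j-1}(j-1)!\,m(\beta_1)\cdots m(\beta_j),$$
summed over partitions $\{\beta_1,\dots,\beta_j\}$ of $\beta$. The sum of $\prod(\text{block size}-1)!$ over partitions of a $j$-set is $j!$. So in both models
$$\mathcal W_e\le\sum_{\text{ordered partitions }(\beta_1,\dots,\beta_j)\text{ of }e}\ \prod_i|m(\beta_i)|.$$

Suppose $u$ of the blocks contain leaves. By (9), the product is at most $C^{t_e}w(a_e,t_e)$ times
$$\theta^{j-1}\quad(u=0),\qquad(L/n)^{u-1}\theta^{j-u}\quad(u\ge1).$$
A $k$-set has at most $j^k$ ordered partitions into $j$ blocks. For $1\le k\le400L$,
$$\sum_{j\ge1}j^kn^{-(j-1)/200}\le\Big(\sum_{j\ge1}je^{-(j-1)/80000}\Big)^k\le C^k.\tag{10}$$
If $\Gamma=1$, both $\theta$ and $L/n$ are at most $n^{-1/200}$, so (10) proves (8). If $\Gamma=L$, apply (10) to the ordered partition of the leaves alone, if there are any. Then insert the other edges one at a time. Each has at most $CL$ possible places, and $\theta\le1$. This again proves (8).

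**Step 3: the deterministic sum.** We claim that
$$|Z(\omega)|\le n\,(n\nu)^{g_0}\,\nu^{f+1-|\omega|}.\tag{11}$$

Traverse $\mathcal E$ by a walk, taking matrix factors in order. A thin factor is one *thin step*, and a leaf is one *leaf step*. To cross a node with arguments $D_1,\dots,D_j$, traverse $D_1$, make a *return step* to the starting vertex, traverse $D_2$, and so on, ending after $D_j$. The walk visits every vertex and uses each thin edge once.

Put the $n\times n$ all-ones matrix on every leaf step and return step. It is $n$ times a $(1/n)$-thin matrix. Now $Z(\omega)$ is a sum as in Lemma 7. For each all-ones step, assign a factor $\sqrt n$ to each of the two products in that lemma.

Exactly $|\omega|-1$ steps enter a class not visited before. None is a return step. The number $u$ of leaf steps among them is at most $g_0$, because each bundle supplies at most one. Hence $f-(|\omega|-1-u)$ thin steps enter a class already visited. The first product, with its assigned factors, equals
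$$n^{u/2}\nu^{(f+1-|\omega|+u)/2}\le(n\nu)^{g_0/2}\nu^{(f+1-|\omega|)/2}.$$
Reversing the walk gives the same bound for the second product, since a return step leaves a vertex that is visited again. This proves (11).

**Step 4: connectivity.** From every chain that is an argument of a node, delete the edge of one of its own thin factors. This deletes $t$ edges. By induction on the nesting, the graph stays connected: the two pieces of such a chain remain attached to the two ends of the node's random edge.

In the entry case, also delete one top-level thin factor from all but one of the $2q$ copies of $T$ and $T^*$. The remaining copy still joins their common endpoints.

Put $\chi=0$ in the trace case and $\chi=2q-1$ in the entry case. The quotient graph by $\omega$ is connected and has at most $f-t-\chi+g_0+g_1$ distinct edges. Therefore
$$x:=f+1-|\omega|+g_0\ \ge\ t-g_1+\chi.\tag{12}$$
Since $\nu L\le1$ and $\nu L/\theta=\eta^2/\Gamma^2$, (7) and (12) give
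$$\Gamma^t\nu^x\theta^{-(t-g_1)}=L^{-x}(\nu L)^{x-(t-g_1)}\,\Gamma^t\Big(\frac{\nu L}\theta\Big)^{t-g_1}\le L^{-x}(\nu L)^\chi\eta^t.$$
Combining this with (8) and (11), the summand of (6) is at most
$$n\,(C\eta)^{a+t}(\nu L)^\chi\;L^{|\omega|-f-1-a/2}\prod_e h_{a_e},\tag{13}$$
where $h_0=1$, $h_1=L^{-1/2}$, and $h_k=k^{k/2}$ for $k\ge2$.

**Step 5: comparison in dimension $O(\log n)$.** It remains to prove
$$\sum_\omega L^{|\omega|}\prod_eh_{a_e}\le C^{qs}L^{f+1+a/2}.\tag{14}$$

There is a centred sub-Gaussian variable $\zeta$ with $\mathbb E\zeta^k\ge k^{k/2}$ for all $k\ge2$. Indeed, let $g$ be standard normal. Let $\zeta_0$ equal $2+|g|$ with probability $p_0=1/(3+\mathbb E|g|)$, and $-1$ otherwise. Then $\mathbb E\zeta_0=0$ and
$$\mathbb E\zeta_0^k\ge p_0\,\mathbb E\big[(2+|g|)^k-(2+|g|)\big]\ge\tfrac{p_0}2\,\mathbb E|g|^k,$$
so a constant multiple of $\zeta_0$ works.

Let $N=6qs$. Let $H$ be a symmetric $N\times N$ matrix whose entries on and above the diagonal are independent copies of $\zeta+L^{-1/2}$. Then $\mathbb EH_{ij}^k\ge h_k$ for every $k\ge0$. The standard net bound for sub-Gaussian matrices gives $\mathbb E\|H\|^a\le(C\sqrt L)^a$, since $a\le N\le1200L$.

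Form a new expression $\mathcal E'$ from $\mathcal E$, with labels in $[N]$. Replace each leaf by $H$. Replace each thin matrix, and each $\xi^{(j)}$ with $j\ge1$, by the $N\times N$ all-ones matrix.

The operator norm is submultiplicative for both ordinary and entrywise products, and the all-ones matrix is the identity for the entrywise product. Hence
$$|\mathcal E'|\le N^{1+f}\|H\|^a.$$
On the other hand, group the labelings in $\mathcal E'$ by their exact pattern $\omega$ of equalities. All expectations are nonnegative, and $N-|\omega|\ge L$. Therefore
$$\mathbb E\mathcal E'\ge\sum_\omega N(N-1)\cdots(N-|\omega|+1)\prod_eh_{a_e}\ge\sum_\omega L^{|\omega|}\prod_eh_{a_e}.$$
This proves (14).

By (13) and (14), $\mathbb E\mathcal E\le nC^{qs}\eta^{a+t}(\nu L)^\chi$. Take $2q$-th roots, using $n^{1/q}\le e^s$ and $(\nu L)^{-1}\le n$. ∎

## 4. Proof of Theorem 3

We construct approximate minimizers of $F$ and of small linear perturbations of $F$. Together they will determine every entry of the true minimizer to high accuracy.

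Put $\delta=n^{-10}$ and $k_*=\lceil40L\rceil$. Let $\Theta$ range over $0$ and the matrices $\pm\delta\eta\nu E_x$. There are at most $n^2$ choices.

### 4.1 The formal solution

For each $\Theta$, define formal series $W(z)=\sum_{k\ge1}z^kW_k$ and $\Delta(z)=\sum_{k\ge0}z^k\Delta_k$ by
$$W=z\big(\xi^{(0)}+b\mathbf J+\Theta\big)+\sum_{j\ge1}\xi^{(j)}\circ(z\Delta)^{\circ j},\qquad\Delta=\Phi(W).\tag{15}$$
Here $\Delta_0=\Phi_0$, the coefficient $W_k$ depends on $\Delta_0,\dots,\Delta_{k-1}$, and $\Delta_k$ depends on $W_1,\dots,W_k$. So the coefficients are well defined. They are real dilations, because $\Phi$ maps small real dilations to real dilations.

Both $b\mathbf J/\eta$ and $\Theta/(\delta\eta)$ are thin. By Lemma 5 and induction, for $k\ge1$ the matrices $W_k$ and $\Delta_k$ are mixtures of expressions $\eta^dT$. Here $T$ is a term, $d$ counts the uses of $b\mathbf J$ and $\Theta$, and
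$$d+a(T)+t(T)=k.$$
For $\Delta_k$, every such $T$ is a chain.

*The terms have size at most $4k$.* The nodes and the uses of $b\mathbf J,\Theta$ together number at most $k$. There are at most $k+1$ chains, so Lemma 5 supplies at most $2k+1$ further thin factors.

*The mixtures have mass at most $C^k$.* Their generating functions are majorized coefficientwise by the solution of
$$\mathsf w=3z+\frac{z\mathsf d}{1-z\mathsf d},\qquad\mathsf d=\frac1{1-C\mathsf w},$$
and this solution is analytic at $z=0$ by the implicit function theorem.

Every expression that uses $\Theta$ carries an additional factor $\delta$. Thus $\Delta_k^\Theta-\Delta_k^0$ is a mixture of the same kind with mass $\delta C^k$.

For $1\le k\le k_*$, apply Proposition 6 with $s=4k$ and $q=\lceil L/k\rceil$. By Minkowski's inequality, each of
$$\|W_k\|,\qquad\|\Delta_k\|,\qquad\frac{\|\Delta_k\|_\infty}{\nu L},\qquad\frac{\|\Delta_k^\Theta-\Delta_k^0\|}{\delta}\tag{16}$$
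has $2q$-th moment at most $(C\eta)^{2qk}$. By Markov's inequality, each exceeds $(e^{10}C\eta)^k$ with probability at most $n^{-20}$.

Now fix $\eta\le1/4$ so that $e^{10}C\eta\le c/8$, with $c$ from Lemma 5. Outside an event of probability at most $4k_*n^{-18}$,
$$\text{all quantities in (16) are at most }c\,8^{-k},\text{ for all }\Theta\text{ and }1\le k\le k_*.\tag{17}$$

Sampling with replacement is Poisson sampling conditioned on having $m$ observations. That event has probability at least $1/(e\sqrt m)\ge1/(2n)$. Hence (17) has probability at least $1-n^{-10}$ in both models of the theorem. The rest of the proof is deterministic.

### 4.2 Approximate minimizers

In both models, the number of observations divided by $p$ is at most $n^3$. By (A1), for real $\Delta,\Delta'$,
$$\|\Psi(\Delta)-\Psi(\Delta')\|\le n^4\|\Delta-\Delta'\|_\infty.\tag{18}$$
Likewise, $\|\xi^{(1)}\circ Z\|$ and $\|\sum_{j\ge1}\xi^{(j)}\circ Z^{\circ j}\|$ are at most $Cn^3$ for complex $Z$ with $\|Z\|_\infty\le\min(1,\tau)/2$.

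Let $\widetilde W(z)$ and $\widetilde\Delta(z)$ be the series truncated at degree $k_*$. For $|z|\le3$, (17) and (3) give
$$\|\widetilde W(z)\|\le c,\qquad\|\widetilde\Delta(z)\|\le2,\qquad\|z\widetilde\Delta(z)\|_\infty\le6\nu L\le\min(1,\tau)/2.$$

Substitute these polynomials into the two equations (15). The two residuals are holomorphic on $|z|\le3$ and vanish to order $k_*+1$ at zero. They are bounded on this disc by $n^4$; for the first equation, use also
$$\xi^{(0)}+b\mathbf J+\Theta=W_1-\xi^{(1)}\circ\Delta_0.$$
By the Schwarz lemma, both residuals have norm at most $n^43^{-k_*}\le n^{-36}$ at $z=1$.

Put
$$X_\Theta=S\big(M+\widetilde W^\Theta(1)\big),\qquad G_\Theta=\widetilde W^\Theta(1)-\Psi(X_\Theta-M).$$
Then $\|X_\Theta-M-\widetilde\Delta^\Theta(1)\|\le n^{-36}$. By (4), (5), (17) and (18),
$$G_\Theta\in\partial F(X_\Theta),\qquad\|G_\Theta-\Theta\|\le n^{-30},\qquad\|X_\Theta-X_0\|_\infty\le2\delta.\tag{19}$$

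### 4.3 Every minimizer is close to $X_0$

A minimizer $\widehat M$ exists because $\rho$ is bounded below. Let $D=\|\widehat M-X_0\|_\infty$. Choose $\Theta=\pm\delta\eta\nu E_x$ at a position where this maximum is attained, with the sign of $(\widehat M-X_0)_x$.

Since $G_\Theta$ is a subgradient and $\widehat M$ is a minimizer, $\langle G_\Theta,\widehat M-X_\Theta\rangle\le0$. Therefore (19) gives
$$\delta\eta\nu\,(D-2\delta)\le\langle\Theta,\widehat M-X_\Theta\rangle\le\langle\Theta-G_\Theta,\widehat M-X_\Theta\rangle\le n^{-28}(D+2\delta).$$
As $\delta\eta\nu\ge n^{-12}$, it follows that $D\le3\delta$. Consequently
$$\|\widehat M-M\|_\infty\le3\delta+n^{-36}+\nu+c\,\nu L/7\le\nu L.$$

Let $\widehat W=\Psi(\widehat M-M)$. By (18) and (19), it is within $n^{-5}$ of $\widetilde W^0(1)$, so $\|\widehat W\|\le1/4$. Since $\widehat M=S(M+\widehat W)$, we get $\|\widehat M-M\|\le5/4$.

By Weyl's inequality, $M+\widehat W$ has $r_\lambda$ singular values at least $5/4$, and its others are at most $3/4$. Hence $\widehat M$ has rank $r_\lambda$, and
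$$\|\widehat M-M\|_F\le\tfrac54\sqrt{2r}\le2\sqrt r.$$
So every minimizer has rank $r_\lambda$ and satisfies (2).

### 4.4 Uniqueness

By (A1), $\psi$ is analytic and nonconstant, so $\rho$ is strictly convex. All minimizers therefore agree at the observed positions. They share the same nuclear norm and the same matrix $G=-\nabla\mathcal L(\widehat M)$.

The matrix $G=M+\widehat W-\widehat M$ has exactly $r_\lambda$ singular values equal to $1$, and its others are smaller. Let $\widehat U,\widehat V$ hold the corresponding singular vectors. Every minimizer $X$ satisfies $\langle G,X\rangle=\|X\|_*$, which forces $X=\widehat UA\widehat V^\top$ with $A\succeq0$ of size $r_\lambda$.

Suppose two different matrices $A,A'$ gave minimizers. Along the line through them, the trace and the observed entries are constant. Every positive semidefinite point of this line therefore gives a minimizer. A line of constant trace must leave the positive semidefinite cone, so it contains a singular positive semidefinite point. That point gives a minimizer of rank less than $r_\lambda$, a contradiction. ∎

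## 5. Proofs of Theorems 1 and 2

**Theorem 1.** For $\psi(y)=y$, condition (A1) holds with $K=1$ and every $\tau$. Condition (A2) holds with $v=B=\sigma$, and $b=0$. Since $np\ge L$, we have $B\sqrt L/p\le\sigma\sqrt{n/p}$. Apply Theorem 3. ∎

**Theorem 2.** The function $\rho_h'(z)=z(1+z^2/h^2)^{-1/2}$ is holomorphic and bounded by $h$ on the strip $|\operatorname{Im}z|\le h/2$. For real $y$ it satisfies $|\rho_h'(y)|\ge\min(|y|,h)/\sqrt2$.

In both cases $h\ge\sigma$. Taking $\gamma=0$ in case (b), Jensen's inequality gives
$$\alpha:=\mathbb E\rho_h''(\varepsilon)=\mathbb E(1+\varepsilon^2/h^2)^{-3/2}\in\big[2^{-3/2}(1-\gamma),\,1\big].$$
We apply Theorem 3 to the loss $\rho_h/\alpha$ and the penalty $\lambda/\alpha$, which define the same estimator. By Cauchy's estimates, (A1) holds with $\tau=h/2$ and an absolute constant $K$. Condition (A2) holds with $B\le Ch$ and $v\le C(\sigma+\sqrt\gamma\,h)$. The assumption on $\sigma_r(M)$ gives the gap condition and $r_{\lambda/\alpha}=r$.

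In case (a), symmetry gives $b=0$, and
$$v\sqrt{\frac np}+\frac{B\sqrt L}p\le C\sigma\sqrt{\frac np}+CC_2\,\lambda\nu\ell\Big(\sqrt{\frac{\gamma n}p}+\frac{\sqrt L}p\Big).$$
Choose $C_2$ large, so that the upper bound on the penalty in Theorem 3 holds. Then choose $C_1$ and the constant in the sampling condition large, so that the lower bound holds.

In case (b), the inequality $|y-\rho_h'(y)|\le y^2/h$ gives $|b|\le C\sigma^2/h$. Each of $v\sqrt{n/p}$, $B\sqrt L/p$ and $n|b|$ is then at most $C\sigma L^{1/4}\sqrt{n/p}$. Finally, $\lambda\nu\ell/h=C_1\nu\ell\sqrt L/p$ is small by the sampling condition. ∎

## 6. Proof of Theorem 4

Write $\Delta^\perp=(I-UU^\top)\Delta(I-VV^\top)$ and $\Delta^\parallel=\Delta-\Delta^\perp$. Put
$$\mathcal N(\Delta)=\sum_{i,j}R(\Delta_{ij})+\lambda\|\Delta^\perp\|_*.$$
Fix $u>0$ with $u\ge64\sigma r\lambda^2/\alpha$, and suppose $\mathcal N(\Delta)\le u$.

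The entries of $\Delta$ with magnitude at most $\sigma$ have sum of squares at most $\sigma u/\alpha$. The other entries have sum of magnitudes at most $u/\alpha$. Hence, for every matrix $A$,
$$|\langle A,\Delta\rangle|\le\frac{u\,\|A\|_F}{8\lambda\sqrt r}+\frac{u\,\|A\|_\infty}\alpha.\tag{20}$$
The hypotheses give $\lambda\|UV^\top\|_\infty\le C_1\sqrt{2\nu/p}\le\alpha/8$. Thus $\lambda|\langle UV^\top,\Delta\rangle|\le u/4$.

Let $\Xi=p^{-1}\sum_k\epsilon_kE_{x_k}$, with independent uniform signs $\epsilon_k$. We have $\langle\Xi,\Delta\rangle=\langle\Xi,\Delta^\perp\rangle+\langle\Xi^\parallel,\Delta\rangle$ and $\|\Xi^\parallel\|_F\le\sqrt{2r}\,\|\Xi\|$. So (20) gives
$$\sup_{\mathcal N(\Delta)\le u}|\langle\Xi,\Delta\rangle|\le\frac{2u\|\Xi\|}\lambda+\frac{u\|\Xi^\parallel\|_\infty}\alpha.\tag{21}$$

Let $q=\lceil5L\rceil$. Apply Proposition 6 to a single leaf, for the squared loss with noise $\pm\eta\sqrt{p/n}$. This gives
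$$(\mathbb E\|\Xi\|^{2q})^{1/2q}\le C\sqrt{n/p}.$$
Conditioning to obtain sampling with replacement costs only a factor $(2n)^{1/2q}\le C$.

Next, $\Xi_x^\parallel=\langle\Xi,E_x^\parallel\rangle$, where $\|E_x^\parallel\|_F^2\le2\nu$ and $\|E_x^\parallel\|_\infty\le2\nu$. Bernstein's inequality and a union bound give
$$(\mathbb E\|\Xi^\parallel\|_\infty^{2q})^{1/2q}\le C\sqrt{\nu L/p}.$$

Now put
$$Z=\sup_{\mathcal N(\Delta)\le u}\Big|\mathcal L(M+\Delta)-\mathcal L(M)-\sum_{i,j}R(\Delta_{ij})\Big|.$$
The maps $y\mapsto\rho(\varepsilon_k-y)-\rho(\varepsilon_k)$ are $1$-Lipschitz and vanish at zero. By symmetrization and contraction [10, Lemma 6.3 and Theorem 4.12], $(\mathbb EZ^{2q})^{1/2q}$ is at most four times the same moment norm of the left side of (21). By Markov's inequality, with probability at least $1-n^{-10}$,
$$Z\le Cu\Big(\frac{\sqrt{n/p}}\lambda+\frac{\sqrt{\nu L/p}}\alpha\Big)\le\frac u4,$$
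provided the constants in the theorem are large enough.

The subgradient inequality for the nuclear norm is
$$\|M+\Delta\|_*-\|M\|_*\ge\langle UV^\top,\Delta\rangle+\|\Delta^\perp\|_*.$$
On the event above, it shows that $F(M+\Delta)-F(M)\ge u/2$ whenever $\mathcal N(\Delta)=u$. Since $F$ is convex and $\mathcal N$ is continuous with $\mathcal N(0)=0$, every minimizer satisfies $\mathcal N(\widehat M-M)<u$.

Take $u=64\sigma r\lambda^2/\alpha$, or let $u\downarrow0$ if $\sigma=0$. This proves the first bound. The second follows from
$$|y|\le R(y)/\alpha+\sqrt{\sigma R(y)/\alpha},$$
together with Jensen's inequality and $rn/m\le\alpha^2$. ∎
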